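\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SP}{\operatorname{SP}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Zl}{{\mathbb{Z}_{(p)}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\CA}{{\mathcal{A}}}
\newcommand{\CL}{{\mathcal{L}}}
\newcommand{\CM}{{\mathcal{M}}}
\newcommand{\CV}{{\mathcal{V}}}
\newcommand{\K}{{\mathbf{K}}}
\newcommand{\bF}{\bar{F}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\Gm}{\Gamma}
\newcommand{\Sg}{\Sigma}
\newcommand{\lm}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\Sgip}{\Sigma^\infty_+}
\newcommand{\ot}{\otimes}
\newcommand{\tm}{\times}

\newtheorem{theorem}{Theorem}[section]
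\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{The Whitehead conjecture for $ku$ and for finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We consider the rank filtration (at a prime $p$) of the $K$-theory
 spectrum of $F$, where $F$ is either $\C$ with its usual topology, or
 a finite field with $|F|=1\pmod{p}$ (mod $4$ if $p=2$).  We prove
 that the layers form a resolution by retracts of suspension spectra,
 which splits on passage to infinite loop spaces.  In particular, the
 rank spectral sequence collapses at $E^2$.  We deduce the
 $bu$-analogue of the Whitehead conjecture, posed by Arone and Lesh.
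 For finite $F$ we also identify the layers as Steinberg summands and
 determine their Morava $E$-theory.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

Fix a prime $p$, and localise all spectra at $p$.  Let $F$ be either a
finite field of order $q=1\pmod{p}$ (with $q=1\pmod{4}$ if $p=2$), or
the field $\C$ with its usual topology.  Let $\CV$ be the groupoid of
finite-dimensional vector spaces over $F$.  Direct sum makes
$B\CV=\coprod_dBGL_d(F)$ into an $E_\infty$ space, and we write $\K$
for the associated connective spectrum.  This is the algebraic
$K$-theory of $F$ in the first case, and $ku$ in the second.

For finite $F$ and odd $p$, Hutchinson, Marsh and
Strickland~\cite{HMS} showed that the Morava $E$-theory of $B\CV$ is a
polynomial ring, with generators in rank $p^k$ for every $k$.  They
also compared $\CV$ with the symmetric monoidal groupoid freely
generated by lines.  Here we take up the question behind that
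comparison: if lines are the generators, what are the relations, and
the higher relations among those?  The statement about generators is
classical~\cite{SeCP,HS}.

\begin{theorem}[Segal, Harris--Segal]\label{thm-segal}
 The map $\Omega^\infty\Sgip BF^\tm\to\Omega^\infty\K$ has a section.
\end{theorem}

This does not describe the fibre, which contains the $p$-torsion in
the stable homotopy groups of spheres.  We will extend
Theorem~\ref{thm-segal} to a complete resolution, in the following
sense of Kuhn~\cite{KuSp}.

\begin{definition}\label{defn-exact}
 A spectrum is \emph{projective} if it is a retract of a suspension
 spectrum.  A chain complex in the homotopy category of spectra is
 \emph{exact} if $[\Sgip Y,-]$ takes it to an exact sequence for every
 space $Y$.  A projective resolution is \emph{minimal} if every chain
 endomorphism covering the identity is an equivalence in each degree.
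\end{definition}

There is a rank filtration $0=\K_0\to\K_1\to\dotsb\to\K$, in which
$\K_m$ is built from vector spaces of dimension at most $m$, and
$\K_1=\Sgip BF^\tm$.  (See Section~\ref{sec-rank}.)  We put
\[ T(k)=\Sg^{-k}\K_{p^k}/\K_{p^k-1}, \qquad
   Z(k)=\Sg^{-k}\K/\K_{p^k-1}.
\]
When $F$ is finite we also put $r=v_p(q-1)$, and we let $\Gm_k$ be the
central product of a cyclic group of order $p^r$ with the Heisenberg
group of order $p^{1+2k}$.

\begin{theorem}\label{thm-main}\leavevmode
 \begin{itemize}
  \item[(a)] We have $\K_m/\K_{m-1}=0$ unless $m$ is a power of $p$.
   There are thus cofibre sequences $Z(k+1)\to T(k)\to Z(k)$, which
   splice to give a complex
   \[ \dotsb\to T(2)\to T(1)\to T(0)\to\K\to 0. \]
  \item[(b)] Each $T(k)$ is projective.  If $F$ is finite, then $T(k)$
   is the summand of $\Sgip B\Gm_k$ given by the Steinberg idempotent
   of $Sp_{2k}(\Fp)$.
  \item[(c)] The complex in~(a) is exact, and
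   $\Omega^\infty T(k)\simeq\Omega^\infty Z(k)\tm\Omega^\infty Z(k+1)$.
  \item[(d)] The homotopy spectral sequence of the filtration
   $\{\K_{p^k}\}_{k\geq 0}$ is concentrated in the column $k=0$ from
   $E^2$ onwards.  Any element of $\pi_*\K_m$ that dies in $\pi_*\K$
   already dies in $\pi_*\K_{pm}$.
  \item[(e)] Let $F$ be finite, and let $E$ be Morava $E$-theory of
   height $n\geq 1$.  Then $E^1T(k)=0$, and $E^0T(k)$ is free over
   $E^0$ of rank
   \[ p^{nr-k+k(k-1)/2}\binom{n}{k}_p, \]
   where the last factor is a Gaussian binomial coefficient.  After
   $K(n)$-localisation, the complex in~(a) is split exact and vanishes
   in degrees $k>n$.
 \end{itemize}
\end{theorem}
\begin{proof}
 Parts~(a) and~(b) are Corollary~\ref{cor-layers}.  Parts~(c) and~(d)
 are Corollaries~\ref{cor-section} and~\ref{cor-collapse}, and
 part~(e) is Proposition~\ref{prop-morava}.
\end{proof}

If we replace $B\CV$ by $\N$, then $\K$ becomes $H\Z$, and $\K_m$
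becomes the symmetric power $\SP^m$ of the sphere spectrum.  The
analogue of~(c) is then the Whitehead conjecture, proved by
Kuhn~\cite{KuWh} for $p=2$ and by Kuhn and Priddy~\cite{KP} for $p>2$.
It says that the spectra $L(k)=\Sg^{-k}\SP^{p^k}/\SP^{p^k-1}$ form a
projective resolution of $H\Z$.

Arone and Lesh~\cite{AL1} constructed a sequence
$ku=A_0\to A_1\to\dotsb\to H\Z$ that closely resembles the symmetric
power filtration.  By~\cite{AL2}, one can define $A_m$ as the pushout
of $ku\leftarrow\K_m\to\SP^m$, with $F=\C$.  We put
\[ \tT(k)=\Sg^{-k-1}A_{p^k}/A_{p^k-1}, \]
so $\tT(0)=\Sg^\infty\C P^\infty$.  They conjectured the following
result, which is known as the $bu$-Whitehead conjecture.

\begin{theorem}\label{thm-AL}
 At every prime, the spectra $\tT(k)$ form a minimal projective
 resolution of the connected cover of $ku$.  For $m\geq 1$, the map
 $A_m\to A_{pm}$ is zero on all homotopy groups of positive degree.
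\end{theorem}
\begin{proof}
 Combine Proposition~\ref{prop-AL-exact} and
 Corollary~\ref{cor-minimal}.
\end{proof}

Three points about the method are worth stating at the outset.
\begin{itemize}
 \item We never calculate the boundary maps $T(k+1)\to T(k)$.  Instead
  we start with a very large resolution of $\K$, which is exact by the
  group completion theorem, and cancel most of it one rank at a time.
 \item The cancellation is a statement about the Bredon homology of
  the poset of direct sum decompositions of $F^m$.  We find a single
  condition on $p$-subgroups that makes their fixed points
  contractible, and that holds for a normal $p$-subgroup of every
  stabiliser.  No other fixed point sets need to be examined.
 \item All the group theory is done over finite fields.  We reach $\C$
  by lifting $p$-subgroups to Witt rings.
\end{itemize}

\begin{remark}
 Let $p$ be odd and let $F_0$ be any finite field of characteristic
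 different from $p$.  Adjoining the $p$'th roots of unity gives a
 field $F$ as above, whose Galois group over $F_0$ has order prime to
 $p$.  The invariant summand of our resolution is then a projective
 resolution of the $K$-theory spectrum of $F_0$.  At $p=2$ we do not
 treat the case $q=3\pmod{4}$.
\end{remark}

\begin{remark}
 Arone and Lesh also proposed that a particular contracting homotopy
 should come from the Weiss tower of $V\mapsto BU(V)$.  We prove that
 contracting homotopies exist on the level of infinite loop spaces,
 but we make no claim about the Weiss tower.
\end{remark}

\subsection{Outline of the paper}

\begin{itemize}
 \item Section~\ref{sec-groups} collects the facts that we need about
  $p$-subgroups of $GL_m(F)$.
 \item Section~\ref{sec-bredon} calculates the Bredon homology of the
  poset of decompositions.
 \item Section~\ref{sec-rank} defines the rank filtration and
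  constructs the large resolution.
 \item Section~\ref{sec-layers} splits the graded pieces of that
  resolution, first for finite fields and then for $\C$.
 \item Section~\ref{sec-exact} deduces that the complex of layers is
  exact.
 \item Section~\ref{sec-AL} proves the conjecture of Arone and Lesh.
 \item Section~\ref{sec-morava} gives the chromatic consequences, and
  compares them with~\cite{HMS}.
 \item Appendix~\ref{apx-index} lists the main notation.
\end{itemize}

\subsection{Related work}

The stable rank filtration is due to Rognes~\cite{Ro}.  We use the
variant based on direct sums from~\cite{AL2}, where the conjecture is
also related to exactness of a complex built from this filtration.
For $F=\C$, the vanishing in Theorem~\ref{thm-main}(a), and the
connection between the layers, Heisenberg groups and symplectic
buildings, go back to~\cite{AL1,AL2}.  The model for these is the
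description of $L(k)$ by Mitchell and Priddy~\cite{MP}.  The classical
Whitehead conjecture was linked to the Goodwillie tower of $S^1$ by
Behrens~\cite{Be} and Kuhn~\cite{KuHe}, using calculations in the
homology of infinite loop spaces.

The idea of approaching such theorems through Bredon homology with
Mackey functor coefficients belongs to Arone, Dwyer and
Lesh~\cite{ADL}, who made the calculation for partition complexes.
With the $bu$-Whitehead conjecture in view, the fixed points of
$p$-toral subgroups on the unitary decomposition poset were studied by
Bergner, Joachimi, Lesh, Stojanoska and Wickelgren~\cite{BJLSW}, and
by Arone and Lesh~\cite{AL3}.  Lemma~\ref{lem-rigid}(b) is a simple
case of the refinement arguments used there.  We also rely on the
vanishing theorems of Jackowski, McClure and Oliver~\cite{JMO}.
Proposition~\ref{prop-classify} is a fragment of the classification of
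radical subgroups by Alperin and Fong~\cite{AF} and An~\cite{An}, for
which we include a direct proof.

\section{Subgroups of general linear groups}
\label{sec-groups}

\begin{convention}
 In this section and the next, $F$ is finite, $m\geq 1$, $V=F^m$ and
 $G=GL_m(F)$.  We write $\mu$ for the Sylow $p$-subgroup of $F^\tm$,
 regarded as a group of scalar matrices.  Our hypothesis on $q$ says
 precisely that $|\mu|=p^r\geq 3$.
\end{convention}

\begin{definition}\label{defn-L}
 A \emph{decomposition} of $V$ is a set of nonzero subspaces whose
 direct sum is $V$.  It is \emph{proper} if it has at least two
 members.  We write $\CL$ for the poset of proper decompositions, with
 $\lm\leq\lm'$ if $\lm$ refines $\lm'$.  We write $\mu^\lm$ for the
 group of automorphisms that act on each member of $\lm$ by some
 scalar in $\mu$.
\end{definition}

\begin{definition}\label{defn-rigid}
 An element of $G$ of $p$-power order is \emph{rigid} if it is
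 diagonalisable over $F$, it is not a scalar, and its set of
 eigenvalues contains no coset of the group of $p$'th roots of unity.
\end{definition}

\begin{lemma}\label{lem-rigid}\leavevmode
 \begin{itemize}
  \item[(a)] For $\lm\in\CL$, the group $\mu^\lm$ is a normal
   $p$-subgroup of the stabiliser of $\lm$, and it contains a rigid
   element.
  \item[(b)] If a $p$-subgroup $Q\leq G$ contains a rigid element,
   then $\CL^Q$ is contractible.
 \end{itemize}
\end{lemma}
\begin{proof}
 For~(a), normality is clear.  Let $\zeta$ generate $\mu$, and take
 the element that acts as $\zeta$ on one member of $\lm$ and as $1$ on
 the others.  This is rigid because $\zeta$ has order at least $3$.

 For~(b), we first claim that if a rigid element $z$ permutes the
 members of a decomposition of $V$ or of $\bF\ot_FV$, then it
 preserves each member.  If not, there is an orbit
 $U,zU,\dotsc,z^{t-1}U$ of length $t$ divisible by $p$.  Let $\omega$
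 be a primitive $p$'th root of unity.  On the sum of this orbit, the
 map acting as $\omega^i$ on $z^iU$ conjugates $z$ to $\omega z$.
 This contradicts the condition on eigenvalues.

 Representations of $p$-groups over $\bF$ are monomial, so $Q$
 permutes a decomposition of $\bF\ot_FV$ into lines.  By the claim,
 all rigid elements of $Q$ are diagonal for this decomposition, so
 they commute.  Their joint eigenspaces in $V$ form an element
 $\nu\in\CL^Q$.  If $\lm\in\CL^Q$, then the claim shows that each
 member of $\lm$ is the sum of its intersections with the members of
 $\nu$.  The nonzero intersections form a decomposition
 $\lm\wedge\nu\in\CL^Q$, and the inequalities
 $\lm\geq\lm\wedge\nu\leq\nu$ give a contraction.
\end{proof}

\begin{definition}\label{defn-Gm}
 For $m=p^k$, identify $V$ with the space of functions
 $\mathbb{F}_p^k\to F$.  Let $\Gm_k\leq G$ be generated by $\mu$, the
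 translations, and multiplication by characters.  We put
 $W_k=Sp_{2k}(\Fp)$, and we write $\St_k$ for its Steinberg module
 over $\Zl$, which is projective over $\Zl[W_k]$.
\end{definition}

We recall some standard facts.  The centre of $\Gm_k$ is $\mu$, and
the commutator is a symplectic form on $\Gm_k/\mu=\mathbb{F}_p^{2k}$.
The representation $V$ is absolutely irreducible, and is determined by
its central character.  Thus $N_G(\Gm_k)$ induces all automorphisms of
$\Gm_k$ that fix $\mu$ pointwise, and $N_G(\Gm_k)/F^\tm\Gm_k=W_k$.
Every noncentral $z\in\Gm_k$ is conjugate to $\omega z$, so $\Gm_k$
contains no rigid element.

\begin{proposition}\label{prop-classify}
 Let $P\leq G$ be a $p$-subgroup with no rigid element, and put
 $N=N_G(P)$ and $C=C_G(P)$.  Suppose that $PC/P$ has order prime to
 $p$, and that $N/PC$ has no nontrivial normal $p$-subgroup.  Then
 $m=p^k$ for some $k$, and $P$ is conjugate to $\Gm_k$.
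\end{proposition}
\begin{proof}
 Let $A\leq G$ be a $p$-subgroup normalised by $N$.  Then $N\cap AP$
 is a normal $p$-subgroup of $N$, so it lies in $PC$, so it equals
 $P$.  Thus $P$ is self-normalising in the $p$-group $AP$, and so
 $A\leq P$.  By Lemma~\ref{lem-rigid}(a), it follows that $N$
 stabilises no proper decomposition.

 Every characteristic subgroup of $P$ therefore acts isotypically on
 $V$.  If such a subgroup is abelian then it must be cyclic, and if in
 addition its order divides $p^r$ then it consists of scalars.  A
 theorem of P.~Hall~\cite[Theorem 5.4.9]{Go} describes the $p$-groups
 in which all characteristic abelian subgroups are cyclic.  It says
 that $P$ is a central product $H\circ R$, where $H$ is extraspecial
 or trivial, and either $R$ is cyclic, or $p=2$ and $R$ is dihedral,
 semidihedral or quaternion of order at least $16$.  In the latter
 case the Frattini subgroup of $P$ is cyclic, and its subgroup of
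 order $4$ is characteristic but not central.  This is impossible, as
 $4$ divides $p^r$.  Thus $P=H\circ Z$, where the centre $Z$ is cyclic
 and $P/Z\simeq\mathbb{F}_p^{2k}$ for some $k$.

 The faithful irreducible representations of $P$ over $\bF$ have
 dimension $p^k$ and are determined by their central characters.  As
 $V$ is isotypic, we have $C=GL_a(F')$ and $m=a[F':F]p^k$ for some
 $a$, where $F'$ is obtained from $F$ by adjoining the $|Z|$'th roots
 of unity.  By hypothesis the cyclic group $Z$ is a Sylow $p$-subgroup
 of $C$, so $a=1$.

 Consider the automorphisms of $P$ that are induced by $N$ and are
 trivial on $P/Z$.  They also fix the elements of order $p$ in $Z$, so
 they form a normal $p$-subgroup of $N/C$, and hence they are all
 inner.  The automorphism that is trivial on $H$ and is $z\mapsto z^q$
 on $Z$ preserves the isomorphism class of $V$, so it is one of these.
 It follows that $|Z|$ divides $q-1$, so $F'=F$ and $Z=\mu$ and
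 $m=p^k$.

 If $r>1$, then the two types of extraspecial group give the same
 central product with $\mu$.  If $r=1$ then $p$ is odd, and $P$ has
 exponent $p$, since otherwise the centre of $\{x\in P\mid x^p=1\}$
 would be a noncyclic characteristic abelian subgroup.  In either case
 there is an isomorphism $P\simeq\Gm_k$ fixing $\mu$.  It is given by
 conjugation in $G$, because the central characters agree.
\end{proof}

For a finitely generated $\Z_p$-module $A$, we write $\Rep(A,\Gm_k)$
for the $W_k$-set of conjugacy classes of homomorphisms
$\rho\colon A\to\Gm_k$.  The image of $\rho$ in $\Gm_k/\mu$ is
isotropic, and we say that $\rho$ is \emph{full} if this image has
dimension $k$.

\begin{lemma}\label{lem-steinberg}
 Let $O$ be a $W_k$-orbit in $\Rep(A,\Gm_k)$.  Then
 $\St_k\ot_{W_k}\Zl\{O\}$ is free of rank $p^{k(k-1)/2}$ if the
 members of $O$ are full, and is zero otherwise.  The full orbits
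 biject with the pairs $(A',\chi)$, where $A'\leq A$ with
 $A/A'\simeq\mathbb{F}_p^k$, and $\chi\colon A'\to\mu$ extends to a
 homomorphism $A\to\mu$.
\end{lemma}
\begin{proof}
 Given $\rho$, put $A'=\rho^{-1}(\mu)$ and $\chi=\rho|_{A'}$, and let
 $I$ be the image of $\rho$ in $\Gm_k/\mu$.  If two homomorphisms
 agree modulo $\mu$ and have the same $\chi$, then they differ by a
 character of $I$, so they are conjugate.  The stabiliser of $[\rho]$
 is therefore the pointwise stabiliser of $I$, and by Witt's theorem
 the orbit is determined by $(A',\chi)$.  The preimage of $I$ in
 $\Gm_k$ is isomorphic to $\mu\tm I$, which shows that exactly the
 stated pairs occur.

 The pointwise stabiliser of $I$ is $U\rtimes Sp(I^\perp/I)$, where
 $U$ is the unipotent radical of the parabolic subgroup preserving
 $I$.  The $U$-coinvariants of $\St_k$ form the Steinberg module of
 $GL(I)\tm Sp(I^\perp/I)$.  This has no coinvariants under the second
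 factor unless $I=I^\perp$, and in that case its rank is
 $p^{k(k-1)/2}$.
\end{proof}

\section{Bredon homology}
\label{sec-bredon}

\begin{definition}\label{defn-admissible}
 A \emph{coefficient system} is a covariant functor $\CM$ from finite
 $G$-sets to $\Zl$-modules that takes disjoint unions to direct sums.
 Let $P_0$ be a Sylow $p$-subgroup of $G$.  We say that $\CM$ is
 \emph{admissible} if
 \begin{itemize}
  \item[(a)] the projection $\CM(G/P_0\tm S)\to\CM(S)$ has a section
   that is natural in $S$, and
  \item[(b)] $C_G(P)$ acts trivially on $\CM(G/P)$ for every
   $p$-subgroup $P$.
 \end{itemize}
 Any retract of an admissible system is admissible.
\end{definition}

\begin{example}\label{eg-admissible}
 Let $h$ be an additive functor from the homotopy category of
 $p$-local spectra to $\Zl$-modules.  Then $\CM(S)=h(\Sgip S_{hG})$ is
 admissible.  Indeed, the transfer for the covering
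 $(G/P_0\tm S)_{hG}\to S_{hG}$ is natural in $S$.  Its composite with
 the projection is multiplication by $|G/P_0|$ in homology, and so is
 a natural equivalence.  This gives~(a).  For~(b), note that $N_G(P)$
 acts on $(G/P)_{hG}=BP$ by conjugation, up to homotopy.
\end{example}

\begin{definition}\label{defn-CM}
 Let $\CL_n$ be the set of chains $\lm_1>\dotsb>\lm_n$ in $\CL$, so
 that $\CL_0$ is a point.  We put $C_n(\CM)=\CM(\CL_n)$, with
 differential $\sum_{i=1}^n(-1)^id_i$, where $d_i$ omits $\lm_i$.
\end{definition}

Next, let $W$ be a finite group and let $J$ be a $\Zl[W]$-module.
Choose a simplicial $W$-set whose fixed points are contractible for
$p$-subgroups and empty for all other subgroups.  Let $\Phi$ be its
chain complex relative to the subcomplex where $W$ does not act
freely, and put $\Lambda_*(W;J)=H_*(\Phi\ot_WJ)$.

\begin{lemma}\label{lem-Lambda}\leavevmode
 \begin{itemize}
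  \item[(a)] If $W$ has a nontrivial normal $p$-subgroup, then
   $\Lambda_*(W;J)=0$.
  \item[(b)] Suppose that a normal subgroup $W'$ acts trivially on
   $J$.  Then $\Lambda_*(W;J)$ is zero if $p$ divides $|W'|$, and is
   $\Lambda_*(W/W';J)$ otherwise.
  \item[(c)] $\Lambda_*(W_k;J)$ is $\St_k\ot_{W_k}J$, concentrated in
   degree $k$.
 \end{itemize}
\end{lemma}
\begin{proof}
 The Pontryagin duals of these groups are the groups $\Lambda^*$
 of~\cite{JMO}; see also~\cite{Gr}.  Thus~(a) and~(b) are dual
 to~\cite[Proposition 6.1]{JMO}.  In~(c), the non-free subcomplex is
 equivalent to the poset of nontrivial $p$-subgroups of $W_k$, and so
 to the Tits building.  Thus $\Zl\ot\Phi$ is a complex of free modules
 whose homology is the projective module $\St_k$ in degree $k$.
\end{proof}

\begin{theorem}\label{thm-bredon}
 Let $\CM$ be admissible.  If $m$ is not a power of $p$, then
 $C_*(\CM)$ is acyclic.  If $m=p^k$, then its homology is concentrated
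 in degree $k$, where it is naturally isomorphic to
 $\St_k\ot_{W_k}\CM(G/\Gm_k)$.
\end{theorem}
\begin{proof}
 For a simplicial finite $G$-set $X$, we regard $\CM(X)$ as a chain
 complex.  Identifying $\CL$ with its nerve, we see that $C_*(\CM)$ is
 equivalent to the mapping cone of $\CM(\CL)\to\CM(*)$.

 Let $\mathcal{E}$ be the simplicial $G$-set
 $[n]\mapsto(G/P_0)^{n+1}$.  Then $\mathcal{E}^Q$ is contractible if
 $Q$ is a $p$-group, and is empty otherwise.  For any finite $G$-set
 $S$, the section in Definition~\ref{defn-admissible}(a) contracts the
 augmented complex $\CM(\mathcal{E}\tm S)\to\CM(S)$.  By the
 Eilenberg--Zilber theorem, $\CM(\mathcal{E}\tm X)\to\CM(X)$ is
 therefore a quasi-isomorphism for all $X$.

 Filter $\mathcal{E}\tm X$ by the orders of the stabilisers of
 simplices.  This gives a natural finite filtration of
 $\CM(\mathcal{E}\tm X)$, with associated graded complex
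 \[ \bigoplus_{P}\Phi_P(X)\ot_{N_G(P)/P}\CM(G/P). \]
 Here $P$ runs over the $p$-subgroups up to conjugacy, and $\Phi_P(X)$
 is the chain complex of $(\mathcal{E}\tm X)^P$ relative to
 $\bigcup_{Q>P}(\mathcal{E}\tm X)^Q$.  This is a nonnegatively graded
 complex of free $N_G(P)/P$-modules, so quasi-isomorphisms between such
 complexes survive the tensor product.

 Suppose first that $P$ contains a rigid element.  By
 Lemma~\ref{lem-rigid}(b), the map
 $(\mathcal{E}\tm\CL)^Q\to\mathcal{E}^Q$ is an equivalence for every
 subgroup $Q\geq P$.  These fixed point sets are closed under
 intersection, so Mayer--Vietoris sequences show that
 $\Phi_P(\CL)\to\Phi_P(*)$ is a quasi-isomorphism.  Thus $P$
 contributes nothing to the mapping cone.

 Suppose instead that $P$ contains no rigid element.  We claim that
 $\Phi_P(\CL)$ is acyclic.  It is enough to treat the $G$-sets $\CL_n$
 for $n\geq 1$.  The complex $\Phi_P(\CL_n)$ is a sum over the chains
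 $\sg=(\lm_1>\dotsb>\lm_n)$ fixed by $P$.  The summand for $\sg$ is
 the chain complex of the contractible space $\mathcal{E}^P$ relative
 to
 \[ \bigcup_{P<Q\leq G_\sg}\mathcal{E}^Q, \]
 where $G_\sg$ is the stabiliser of $\sg$.  By the nerve theorem, this
 union is equivalent to the poset of $p$-subgroups $Q$ with
 $P<Q\leq G_\sg$.  Now $A=\mu^{\lm_n}$ is a normal $p$-subgroup of
 $G_\sg$, and it is not contained in $P$, by Lemma~\ref{lem-rigid}(a).
 The inequalities $Q\leq QA\geq PA$ therefore contract the poset,
 which proves the claim.

 The mapping cone thus has a finite filtration whose graded pieces
 have homology $\Lambda_*(N_G(P)/P;\CM(G/P))$, where $P$ runs over the
 classes of $p$-subgroups with no rigid element.  By
 Definition~\ref{defn-admissible}(b) and parts~(a) and~(b) of
 Lemma~\ref{lem-Lambda}, such a term vanishes unless $P$ satisfies the
 hypotheses of Proposition~\ref{prop-classify}.  This leaves nothing
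 if $m$ is not a power of $p$, and only $P=\Gm_k$ if $m=p^k$.  That
 term is given by parts~(b) and~(c) of Lemma~\ref{lem-Lambda}.
\end{proof}

\section{The rank filtration}
\label{sec-rank}

From now on $F$ may be finite or $\C$.  Colimits of spaces and spectra
are homotopy colimits.

\begin{definition}\label{defn-rank}
 A \emph{graded $E_\infty$ space} is an $E_\infty$ space $M$ with an
 $E_\infty$ map to $\N$, called the rank, such that the part of rank
 zero is contractible.  We write $\bar{M}$ for the part of positive
 rank.  Recall that a $\Gamma$-space $X$ has an associated spectrum
 $\colim_n\Sg^{-n}\Sg^\infty X(S^n)$~\cite{SeGm}.  We write $\K(M)$
 for the spectrum of the $\Gamma$-space $S_+\mapsto M^S$.  The tuples
 of total rank at most $m$ form a sub-$\Gamma$-space, whose spectrum
 we call $\K_m(M)$.  We put $\K_m=\K_m(B\CV)$, and we note that
 $\K_m(\N)=\SP^m$.
\end{definition}

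The functors $\K$ and $\K_m$ are built from finite products and
colimits, so they preserve geometric realisations and rational
homology equivalences.  If $Y$ is a space graded in positive ranks, we
write $\mathbb{P}Y=\coprod_{j\geq 0}(Y^j)_{h\Sg_j}$ for the free graded
$E_\infty$ space.

\begin{lemma}\label{lem-free}
 We have $\K(\mathbb{P}Y)=\Sgip Y$, and $\K_m(\mathbb{P}Y)$ is the
 wedge summand $\Sgip Y_{\leq m}$.
\end{lemma}
\begin{proof}
 We have $(\mathbb{P}Y)^S=\mathbb{P}(Y\tm S)$.  Filter the part of
 rank at most $m$ by the number $j$ of points.  The $j$'th quotient
 sends $S^n$ to $(((Y^j)_{\leq m})_+\wedge S^{nj})_{h\Sg_j}$.  This is
 $(nj-1)$-connected, so only $j=1$ contributes to the spectrum.
\end{proof}

\begin{definition}\label{defn-bar}
 Put $B_{-1}=M$ and $B_n=\mathbb{P}\bar{B}_{n-1}$.  These form the
 standard simplicial resolution of $M$ by free graded $E_\infty$
 spaces.  We put $X_n=\K(B_n)$ and $X^m_n=\K_m(B_n)$, so
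 $|X_\bullet|=\K(M)=X_{-1}$ and $|X^m_\bullet|=\K_m(M)$.
\end{definition}

For $n\geq 0$ we have $X_n=\Sgip\bar{B}_{n-1}$, and $X^m_n$ is a wedge
summand of $X_n$.  The face map $d_0\colon X_n\to X_{n-1}$ is adjoint
to the group completion map $\bar{B}_{n-1}\to\Omega^\infty X_{n-1}$.
For $i>0$, the face map $d_i$ is induced by
$d_{i-1}\colon\bar{B}_{n-1}\to\bar{B}_{n-2}$.

\begin{proposition}\label{prop-bar-exact}
 Let $Y$ be a finite complex, and put $h=[\Sgip Y,-]$.  Then the
 augmented chain complex $h(X_\bullet)\to h(\K(M))\to 0$ is exact.
\end{proposition}
\begin{proof}
 As $Y$ is finite, we may argue before localising at $p$.  Let
 $n\geq -1$, and let $z\in h(X_n)$ satisfy $d_iz=0$ for
 $0\leq i\leq n$.  (For $n=0$ the map $d_0$ is the augmentation.)  We
 must find $w\in h(X_{n+1})$ with $d_0w=z$ and $d_iw=0$ for $i>0$.

 Regard $z$ as a map $Y\to\Omega^\infty X_n$, and put
 \[ y=\Sgip z-\Sgip 0\in h(\Sgip\Omega^\infty X_n). \]
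 All faces of $y$ vanish.  By the group completion theorem~\cite{MS},
 $h(\Sgip\Omega^\infty X_n)$ is obtained from $h(\Sgip B_n)$ by
 inverting the translation action of the monoid $\pi_0B_n$.  There is
 thus an element $b\in\pi_0B_n$ such that the translate $b\cdot y$
 lifts to some $y'\in h(\Sgip B_n)$.  Each face $d_iy'$ is killed by
 translation by some element of $\pi_0B_{n-1}$.  The maps
 $d_i\colon\pi_0B_n\to\pi_0B_{n-1}$ are surjective homomorphisms, so
 after translating $b$ and $y'$ further we may assume that $d_iy'=0$
 for all $i$.

 The counit $\Sgip\Omega^\infty X_n\to X_n$ sends $b\cdot y$ to
 $(b+z)-b=z$.  Moreover, we have $\Sgip B_n=S^0\vee X_{n+1}$, and the
 counit restricts to zero on $S^0$ and to $d_0$ on $X_{n+1}$.  Let $w$
 be the component of $y'$ in $h(X_{n+1})$.  Then $d_0w=z$, and
 $d_{i+1}w$ is a component of $d_iy'=0$.
\end{proof}

We now take $M=B\CV$.

\begin{definition}\label{defn-C}
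 Fix $m\geq 1$.  Let $C_n=\bigvee_\sg\Sgip BG_\sg(F)$, where $\sg$
 runs over the $GL_m(F)$-orbits of chains $\lm_1>\dotsb>\lm_n$ of
 proper decompositions of $F^m$, and $G_\sg(F)$ is the stabiliser.
 With the differential of Definition~\ref{defn-CM}, this is a bounded
 chain complex in the homotopy category, and its terms have finite
 type.
\end{definition}

\begin{lemma}\label{lem-normalise}
 The normalised chain complex of $X^m_\bullet/X^{m-1}_\bullet$ is
 $C_*$.  Thus, the skeletal filtration of $\K_m/\K_{m-1}$ is finite,
 with quotients $\Sg^nC_n$.
\end{lemma}
\begin{proof}
 The rank $m$ part of $B_{n-1}$ classifies $m$-dimensional vector
 spaces with a chain $\lm_1\geq\dotsb\geq\lm_n$ of decompositions,
 which need not be proper.  For $i>0$, the face map $d_i$ of
 $X_\bullet$ omits $\lm_i$.  The map $d_0$ omits $\lm_1$ if $\lm_1$
 has only one member.  Otherwise all members of $\lm_1$ have dimension
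 less than $m$, so $d_0$ factors through $X^{m-1}_{n-1}$.  The
 degeneracies either repeat some $\lm_i$ or insert the improper
 decomposition at the start.  The nondegenerate components are
 therefore those indexed by strict chains of proper decompositions.
\end{proof}

\section{The layers}
\label{sec-layers}

Every chain of decompositions is conjugate to a chain of
decompositions into coordinate subspaces, which is unique up to
permutation of the coordinates.  The indexing sets in
Definition~\ref{defn-C} are thus independent of the field.  Each
$G_\sg$ is a group scheme over $\Z$, built from general linear groups
by products and wreath products with symmetric groups.  The face maps
are induced by homomorphisms defined over $\Z$.  Unless stated
otherwise, (co)homology has coefficients in $\Fp$.

\begin{lemma}\label{lem-compare}
 Let $F_1\leq F_2\leq\dotsb$ be finite fields satisfying our
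 congruence, whose union $\bF$ is algebraically closed.  There are
 stable maps $\beta_i\colon\Sgip BG_\sg(F_i)\to\Sgip BG_\sg(\C)$,
 compatible with the face maps and with increasing $i$, which give an
 isomorphism
 \[ \colim_i\,[D,\Sgip BG_\sg(F_i)]\to[D,\Sgip BG_\sg(\C)] \]
 for every finite $p$-torsion spectrum $D$.
\end{lemma}
\begin{proof}
 Choose an embedding of the Witt ring $W\bF$ in $\C$, as
 in~\cite[Section 2]{HMS}.  The map $G_\sg(WF_i)\to G_\sg(F_i)$ is
 surjective, and its kernel is a pro-$\ell$ group, where $\ell\neq p$
 is the characteristic.  Any homomorphism from a finite $p$-group $P$
 to $G_\sg(F_i)$ therefore has a lift, which is unique up to
 conjugacy.  This gives a well-defined homotopy class
 $BP\to BG_\sg(\C)$, and these classes are compatible with inclusion
 and conjugation of $p$-subgroups.  By the stable elements theorem,
 they are the restrictions of a unique $p$-local stable map $\beta_i$.
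 The stated compatibilities follow from uniqueness.

 Choose a map $\beta\colon\Sgip BG_\sg(\bF)\to\Sgip BG_\sg(\C)$
 extending all the $\beta_i$.  It is enough to prove that $\beta$ is
 an isomorphism in mod $p$ homology.  Let $P$ be a Sylow $p$-subgroup
 of the group of permutation matrices in $G_\sg$.  The image of
 $\beta_*$ contains the image of the homology of the monomial group
 $(\Z/p^\infty)^m\rtimes P$.  This group has the same homology as
 $(\C^\tm)^m\rtimes P$, so $\beta_*$ is surjective by the
 Becker--Gottlieb transfer.  On the other hand, Quillen~\cite{QuK}
 showed that $BGL_d(\bF)$ and $BGL_d(\C)$ have the same finite Betti
 numbers.  The Betti numbers of products and extended powers depend
 only on those of the factors, so the same holds for $G_\sg$.  Thus
 $\beta_*$ is an isomorphism.
\end{proof}

We write $\hC_n$ for the $p$-completion of $C_n$.

\begin{proposition}\label{prop-split}
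 If $m$ is not a power of $p$, then the complex $\hC_*$ is
 contractible.  If $m=p^k$, then it is the direct sum of a
 contractible complex and a single spectrum in degree $k$.
\end{proposition}
\begin{proof}
 We first claim that for every spectrum $D$, the complex $[D,\hC_*]$
 is exact, except in degree $k$ when $m=p^k$.  For finite $F$ this
 follows from Theorem~\ref{thm-bredon} and
 Example~\ref{eg-admissible}.  For $F=\C$ it then follows from
 Lemma~\ref{lem-compare}, provided that $D$ is finite and $p$-torsion.
 For general $D$, let $D'$ run over the finite subspectra.  As $C_n$
 has finite type, we have
 \[ [D,\hC_n]=\lim_{D',j}\,[D',C_n/p^j]
             =\lim_{D',j}\,[\Sg^{-1}D'/p^j,C_n].
 \]
 These are cofiltered limits of finite groups, so they preserve
 exactness, and the claim follows.

 Suppose that the complex is exact, in this sense, at its lowest
 nonzero term $\hC_n$.  Taking $D=\hC_n$, we see that the differential
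 into that term has a section, so we can split off a contractible
 summand.  If the complex is exact at its highest nonzero term, then
 the differential out of that term is a monomorphism.  Monomorphisms
 in a triangulated category are split, so we can again remove a
 contractible summand.  The result follows by induction on the length.
\end{proof}

\begin{corollary}\label{cor-layers}
 Parts~(a) and~(b) of Theorem~\ref{thm-main} hold.  Moreover, each
 $Z(k)$ is connective, and has finite homotopy groups if $k>0$.
\end{corollary}
\begin{proof}
 The map $\mathbb{P}(BF^\tm)\to B\CV$ is a rational homology
 equivalence.  For $m>1$, Lemmas~\ref{lem-free}
 and~\ref{lem-normalise} therefore show that $\K_m/\K_{m-1}$ has
 finite homotopy groups, so it is $p$-complete.

 Apply $[D,-]$ to the completed skeletal filtration.  By
 Proposition~\ref{prop-split}, the resulting spectral sequence
 vanishes at $E^2$ unless $m=p^k$, which proves~(a).  For $m=p^k>1$ it
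 gives a natural isomorphism $[D,T(k)]=H_k[D,\hC_*]$, so $T(k)$ is a
 retract of $\hC_k$ by Yoneda's lemma.  The cofibre of $C_k\to\hC_k$
 is rational and $T(k)$ is rationally trivial, so the inclusion of
 $T(k)$ lifts to $C_k$.  Thus $T(k)$ is projective, as is
 $T(0)=\Sgip BF^\tm$.  For finite $F$, Theorem~\ref{thm-bredon} gives
 a natural isomorphism
 \[ [D,T(k)]=\St_k\ot_{W_k}[D,\Sgip B\Gm_k], \]
 and the right hand side is represented by the Steinberg summand.

 Finally, $Z(k)$ is built from the spectra $\Sg^jT(k+j)$ with
 $j\geq 0$.  It is therefore connective and of finite type, and it is
 rationally trivial if $k>0$.
\end{proof}

\section{Exactness}
\label{sec-exact}

\begin{proposition}\label{prop-finite-exact}
 Let $Y$ be a finite complex, and put $h=[\Sgip Y,-]$.  Then the
 sequence
 \[ \dotsb\to h(T(2))\to h(T(1))\to h(T(0))\to h(\K)\to 0 \]
 is exact.
\end{proposition}
\begin{proof}
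 Put $h_t=[\Sg^t\Sgip Y,-]$ for $t\in\Z$.  We have
 $h_t(\hC_*)=\Z_p\ot h_t(C_*)$, and $\Z_p$ is faithfully flat over
 $\Zl$.  By Proposition~\ref{prop-split}, the complex
 $h_t(X^m_\bullet/X^{m-1}_\bullet)$ is therefore acyclic unless
 $m=p^k$.  In that case its homology is $h_t(T(k))$, in degree $k$.

 The chain complex $h(X_\bullet)$ is the union of the subcomplexes
 $h(X^{p^k}_\bullet)$, and the $k$'th quotient has homology only in
 degree $k$.  Just as for cellular homology, the homology of
 $h(X_\bullet)$ is thus computed by the groups $h(T(k))$ and the
 algebraic connecting maps $\partial'\colon h(T(k))\to h(T(k-1))$.  By
 Proposition~\ref{prop-bar-exact}, these form a resolution of $h(\K)$.
 The augmentation is induced by the given map $T(0)=X^1_0\to\K$.

 It remains to check that $\partial'$ has the same kernel and image as
 the topological connecting map $\partial$.  Consider the cofibre
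 sequence
 \[ \Sg^{k-1}T(k-1)\to U\to\Sg^kT(k),
    \qquad U=\K_{p^k}/\K_{p^{k-1}-1}.
 \]
 This is the realisation of a termwise split sequence of simplicial
 spectra.  The skeletal spectral sequence
 $E^2_{st}\Rightarrow h_{s+t}(U)$ is concentrated in the columns
 $s=k-1$ and $s=k$, so it degenerates.  We have
 $E^2_{k-1,0}=\operatorname{cok}(\partial')$ and
 $E^2_{k,0}=\ker(\partial')$.  By naturality, the maps induced by the
 cofibre sequence factor as
 \[ h(T(k-1))\twoheadrightarrow\operatorname{cok}(\partial')
     \rightarrowtail h_{k-1}(U), \qquad
    h_k(U)\twoheadrightarrow\ker(\partial')\rightarrowtail h(T(k)).
 \]
 The kernel of the first composite is the image of $\partial$, and the
 image of the second is the kernel of $\partial$, as required.
\end{proof}

\begin{corollary}\label{cor-section}
 Each map $\Omega^\infty T(k)\to\Omega^\infty Z(k)$ has a section, and
 Theorem~\ref{thm-main}(c) holds.
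\end{corollary}
\begin{proof}
 We claim that $h(T(k))\to h(Z(k))$ is surjective for all finite $Y$.
 For $k=0$ this is part of the proposition.  Suppose that it holds for
 $k-1$.  It then holds with $h_1$ in place of $h$, because
 $\Sg\Sgip Y$ is a retract of $\Sgip(S^1\tm Y)$.  It follows that
 $h(Z(k))\to h(T(k-1))$ is injective.  The image consists of cycles,
 which are boundaries by the proposition, and the claim for $k$
 follows.

 The composite $\Sgip\Omega^\infty Z(k)\to Z(k)\to\Sg Z(k+1)$
 therefore vanishes on every finite subcomplex of
 $\Omega^\infty Z(k)$.  As $Z(k+1)$ has finite homotopy groups, there
 are no nonzero phantom maps to its suspension, so the composite is
 null.  The counit thus lifts to $T(k)$, and the adjoint of a lift is
 the required section.  This gives the product decomposition.  It also
 shows that $[\Sgip Y,-]$ takes $Z(k+1)\to T(k)\to Z(k)$ to a short
 exact sequence for every space $Y$, so the complex is exact.
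\end{proof}

\begin{corollary}\label{cor-collapse}
 Theorem~\ref{thm-main}(d) holds.
\end{corollary}
\begin{proof}
 The $E^1$ page is the complex $\pi_*T(\bullet)$.  All the spectra are
 connective, so this is a resolution of $\pi_*\K$.  If
 $p^{k-1}\leq m<p^k$, then $\K/\K_m\to\K/\K_{pm}$ is the $k$-fold
 suspension of $Z(k)\to\Sg Z(k+1)$, which is zero on homotopy groups.
 This gives the second statement.
\end{proof}

\section{The conjecture of Arone and Lesh}
\label{sec-AL}

In this section $F=\C$.  By the pushout description of $A_m$, the
spectrum $\Sg^{-1}A_m/A_0$ is the fibre of $\K_m\to\SP^m$.  These
fibres filter the connected cover of $ku$, and $\tT(k)$ is the fibre
of $T(k)\to L(k)$.

For a graded $E_\infty$ ring spectrum $R$ whose rank zero part is the
sphere, we write $Q(R)$ for the graded spectrum of derived
indecomposables.  The functor $Q$ is a left adjoint, and can be
computed by stabilising iterated bar constructions~\cite{BM}.
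Comparing with Definition~\ref{defn-rank}, we see that the rank $m$
part of $Q(\Sgip M)$ is naturally $\K_m(M)/\K_{m-1}(M)$.

Put $R=\Sgip B\CV$ and $R''=\Sgip\N$.  Let $R'=\bigvee_d\Sg^\infty MU(d)$
be formed from the Thom spaces of the tautological bundles.  The zero
section and the rank give maps $R\to R'$ and $R\to R''$ of graded
$E_\infty$ rings.  The following splitting is closely related to the
description of the layers in~\cite{AL1,AL2}.

\begin{lemma}\label{lem-thom}
 The map $Q(R)\to Q(R')\vee Q(R'')$ is an equivalence.  Thus,
 $T(k)\to L(k)$ is a split epimorphism, and $\Sg^k\tT(k)$ is
 equivalent to the rank $p^k$ part of $Q(R')$.
\end{lemma}
\begin{proof}
 The bar construction $BR=S^0\wedge_RS^0$ is the suspension of $R$ as
 an augmented $E_\infty$ ring, so $Q(BR)=\Sg Q(R)$.  The pinch map
 gives a ring map
 \[ f\colon BR\to BR\wedge BR\to BR'\wedge BR'', \]
 and $Q(f)$ is the suspension of the map in the statement.  In rank
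 one, $f$ is the equivalence
 $\Sg\C P^\infty_+\to\Sg\C P^\infty\vee S^1$.

 The rings $H_*R$, $H_*R'$ and $H_*R''$ are polynomial on their rank
 one parts.  In each case the bar spectral sequence starts with an
 exterior algebra on classes of rank one, and so collapses.  The
 source and target of $H_*f$ are therefore generated in rank one, and
 have the same finite dimension in each bidegree.  It follows that $f$
 is an equivalence.
\end{proof}

\begin{proposition}\label{prop-AL-exact}
 The spectra $\tT(k)$ form a projective resolution of the connected
 cover of $ku$.  For $m\geq 1$ and $i>0$, the map
 $\pi_iA_m\to\pi_iA_{pm}$ is zero.
\end{proposition}
\begin{proof}
 By Lemma~\ref{lem-thom}, $\tT(k)$ is a retract of $T(k)$, so it is
 projective.  The map $\Omega^\infty ku\to\Omega^\infty H\Z$ also has
 a section.  For any space $Y$ we therefore have a short exact
 sequence of augmented complexes
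 \[ 0\to[\Sgip Y,\tT(\bullet)]\to[\Sgip Y,T(\bullet)]
     \to[\Sgip Y,L(\bullet)]\to 0.
 \]
 The middle complex is exact by Corollary~\ref{cor-section}, and the
 last is exact by the theorem of Kuhn and Priddy~\cite{KuWh,KP}.  The
 first is therefore exact as well.

 For $p^{k-1}\leq m<p^k$, the fibre of $A_m\to H\Z$ is the $k$-fold
 suspension of the analogue of $Z(k)$ for this resolution.  The last
 claim follows by the induction in Corollary~\ref{cor-section} and the
 argument of Corollary~\ref{cor-collapse}.
\end{proof}

We now turn to minimality.  Let $\CA$ denote the Steenrod algebra.

\begin{lemma}\label{lem-detect}\leavevmode
 \begin{itemize}
  \item[(a)] The $\CA$-module $H^*\tT(k)$ embeds in a product of
   modules $H^*BA$, where the groups $A$ are elementary abelian of
   rank at most $k+1$.
  \item[(b)] If $A$ is elementary abelian of rank at most $k$, then
   $\Hom_\CA(H^*\tT(k),H^*BA)=0$.
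 \end{itemize}
\end{lemma}
\begin{proof}
 Put $m=p^k$, let $A$ be any elementary abelian $p$-group, and put
 $h_A(X)=\Hom_\CA(H^*X,H^*BA)$.  By Proposition~\ref{prop-split}, we
 have $H^*T(k)=H^k(H^*C_*)$, and evaluation identifies $H_k(h_AC_*)$
 with $h_A(T(k))$.

 For a compact Lie group $H$, a theorem of Lannes~\cite{La} says that
 the conjugacy classes of homomorphisms $A\to H$ form a basis for
 $h_A(\Sgip BH)$.  Thus $h_A(C_n)$ has a basis consisting of the
 isomorphism classes of pairs $(\rho,\sg)$, where $\rho$ is an
 $m$-dimensional representation of $A$ and $\sg$ is an invariant chain
 of $n$ proper decompositions.  The complex $h_AC_*$ splits as a sum
 of subcomplexes $C^\rho_*$, one for each isomorphism class of $\rho$.

 A pair $(\rho,\sg)$ amounts to a tower of finite $A$-sets with an
 equivariant vector bundle on the top one.  The classification of
 these depends only on the characters of subgroups of $A$, so we get
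 the same complex $C^\rho_*$ over a finite field satisfying our
 congruence.  There it is $C_*(\CM^\rho)$, where $\CM^\rho$ is the
 summand indexed by $\rho$ in the admissible system
 $S\mapsto h_A(\Sgip S_{hG})$.  By Theorem~\ref{thm-bredon} and
 Lemma~\ref{lem-steinberg}, $C^\rho_*$ is acyclic unless $\rho$ comes
 from a full homomorphism $A\to\Gm_k$.  In that case $\rho(A)$ has
 rank $k$ or $k+1$.  If the rank is $k$, then $\rho(A)$ meets the
 centre of $\Gm_k$ trivially, so its character vanishes away from the
 identity, and it acts by the regular representation.

 For~(a), note that $H^*T(k)$ is a summand of $H^*C_k$.  The latter is
 detected on elementary abelian subgroups, because this property holds
 for $GL_d(\C)$ and is inherited by products and by wreath products
 with symmetric groups~\cite[Section 3]{QuA}.  Every nonzero element
 of $H^*T(k)$ is thus detected by a class in some $H_k(C^\rho_*)$.
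 The corresponding homomorphism factors through $H^*B(A/\ker\rho)$,
 and $A/\ker\rho$ has rank at most $k+1$.  The claim follows, as
 $\tT(k)$ is a retract of $T(k)$.

 For~(b), compute $Q(R')$ from the standard simplicial resolution by
 free $E_\infty$ rings.  In rank $m$, the normalised complex consists
 of the Thom spectra of the tautological bundle over the spaces
 $BG_\sg(\C)$.  The Thom isomorphism identifies its cohomology with a
 shift of $H^*C_*$, so its spectral sequence is also concentrated in
 column $k$.  The zero section acts as multiplication by the Euler
 class $c_m\in H^*BGL_m(\C)$.  Lemma~\ref{lem-thom} therefore
 identifies $H^*\tT(k)$ with the submodule $c_m\cdot H^k(H^*C_*)$ of
 $H^*T(k)$, and shows that this is an $\CA$-module summand.  Any
 $\CA$-linear map from it to $H^*BA$ thus extends to $H^*T(k)$.  If
 $A$ has rank at most $k$, then the extension lies in $H_k(C^\rho_*)$
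 with $\rho$ regular, or is zero.  It is then $H^*BGL_m(\C)$-linear
 through $\rho^*$.  The regular representation has a nonzero fixed
 vector, so $\rho^*c_m=0$, and the original map is zero.
\end{proof}

\begin{corollary}\label{cor-minimal}
 The resolution $\tT(\bullet)$ is minimal.
\end{corollary}
\begin{proof}
 The lemma gives $\Hom_\CA(H^*\tT(k+1),H^*\tT(k))=0$, so every map
 $s\colon\tT(k)\to\tT(k+1)$ is zero in cohomology.  By the usual
 comparison argument for projective resolutions, a chain endomorphism
 covering the identity has the form $1+\partial s+s\partial$.  It
 therefore induces the identity in cohomology.  As $\tT(k)$ is
 connective and of finite type, it is an equivalence.
\end{proof}

\section{\texorpdfstring{Morava $E$-theory}{Morava E-theory}}
\label{sec-morava}

In this section $F$ is finite, and $E$ has height $n\geq 1$.

\begin{proposition}\label{prop-morava}
 Theorem~\ref{thm-main}(e) holds.
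\end{proposition}
\begin{proof}
 We saw in the proof of Corollary~\ref{cor-layers} that $T(k)$ is a
 retract of $C_k$.  The monomial subgroup of $G_\sg(F)$ has index
 prime to $p$, so the Sylow $p$-subgroups are products of groups
 $\mu\wr\Z/p\wr\dotsb\wr\Z/p$.  These have even Morava $K$-theory
 by~\cite[Theorem E]{HKR}.  It follows that $E^1T(k)=0$ and that
 $E^0T(k)$ is free of finite rank.

 By~\cite[Theorem C]{HKR}, after a rational extension of scalars,
 $E^0(B\Gm_k)$ is naturally the ring of functions on
 $\Rep(\Z_p^n,\Gm_k)$.  Lemma~\ref{lem-steinberg} then shows that the
 rank of the Steinberg summand is $p^{k(k-1)/2}$ times the number of
 pairs $(A',\chi)$.  There are $\binom{n}{k}_p$ choices of
 $A'\leq\Z_p^n$.  There are $p^{nr}$ homomorphisms $\Z_p^n\to\mu$, of
 which $p^k$ vanish on $A'$, so there are $p^{nr-k}$ choices of
 $\chi$.  This gives the stated rank, which is zero for $k>n$.

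 Finally, $K(n)$-localisation factors through $\Omega^\infty$, by the
 theorem of Bousfield and Kuhn~\cite{KuBK}.  The sections in
 Corollary~\ref{cor-section} can be taken to be pointed, so they split
 the localised cofibre sequences.
\end{proof}

\begin{remark}
 For odd $p$, the polynomial ring of~\cite[Theorem 1.3]{HMS} has
 $N_0=p^{nr}$ generators in rank one, and
 $N_k=p^{(n-1)k+n(r-1)}(p^n-1)$ generators in rank $p^k$ for each
 $k>0$.  In contrast, the proposition shows that the $K(n)$-local
 $E_\infty$ ring $\Sgip B\CV$ has indecomposables only in the ranks
 $1,p,\dotsc,p^n$.  The two counts are related by the Gaussian
 binomial theorem:
 \[ \sum_k\rank(E^0T(k))(-t)^k
     = p^{nr}\prod_{i=0}^{n-1}(1-p^{i-1}t)
     = \Big(\sum_kN_kt^k\Big)\prod_{i=0}^{n-1}(1-p^it).
 \]
 The last product is the reciprocal of the Poincar\'e series of the
 ring of power operations for $E$~\cite{Re}.  This is the identity
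 that one would expect from a free resolution of the module of
 indecomposables over that ring.  It gives an independent check on our
 calculation of the layers.
\end{remark}

\appendix

\section{Index of notation}
\label{apx-index}

\begin{itemize}
 \item $A_m$, $L(k)$, $T(k)$, $\tT(k)$, $Z(k)$: Section~\ref{sec-intro}
 \item $\CL$, $\mu^\lm$ (Decompositions and their scalar groups):
  Definition~\ref{defn-L}
 \item $\Gm_k$, $W_k$, $\St_k$: Definition~\ref{defn-Gm}
 \item $\CL_n$, $C_*(\CM)$ (Bredon chain complex):
  Definition~\ref{defn-CM}
 \item $\K(M)$, $\K_m(M)$ (Rank filtration): Definition~\ref{defn-rank}
 \item $B_\bullet$, $X_\bullet$, $X^m_\bullet$ (Standard resolution):
  Definition~\ref{defn-bar}
 \item $C_*$, $G_\sg$ (Its graded pieces): Definition~\ref{defn-C}
\end{itemize}

\end{document}
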